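\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{convention}[equation]{Convention}
\newtheorem{example}[equation]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calV}{\mathcal{V}}
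\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Fbar}{\overline{\calF}{}_{2d}^{(m)}}

\title[Compact moduli of polarized Calabi--Yau varieties]{Compact moduli of polarized Calabi--Yau varieties and degenerations of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar--Xu and Birkar proved that Calabi--Yau varieties marked with an ample divisor have a projective moduli space. We show that the divisor can be forgotten. In every dimension, the polarized semi-log canonical Calabi--Yau pairs that satisfy an intrinsic semistability condition form an open substack with a projective good moduli space. This space contains, as an open subset, the moduli space of the klt pairs whose polarization has a nonzero section. For $K3$ surfaces of any degree, we obtain a canonical geometric compactification, and we prove that its normalization is semitoroidal.
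\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
A basic problem on $K3$ surfaces, and on Calabi--Yau varieties in general, is to compactify the moduli space of polarized varieties $(X,L)$ by degenerate objects of the same kind (see \cite{FM}). It is the motivation given by Laza \cite{Laza08} for relating Type III degenerations to Thurston's triangulations of the sphere \cite{Thurston}. The moduli space of smooth $(X,L)$ is quasi-projective by Viehweg \cite{Viehweg}. After a base change, every one-parameter degeneration has a limit with semi-log canonical (slc) singularities and trivial canonical class. The difficulty is that there are usually infinitely many such limits. One needs a rule that chooses among them, depends only on the limit itself, and is open in families.

\smallskip

The known general answers change the moduli problem. One possibility is to mark $X$ with a divisor $D\in|L|$ and to take the limit of the pair $(X,\epsilon D)$. By Koll\'ar--Xu \cite{KX} and Birkar \cite{Bir23,Bir22} this gives a projective moduli space, but it has $\dim|L|$ extra parameters. To remove them, one has to find a preferred divisor on every $X$. This was done by Alexeev \cite{Alexeev} for principally polarized abelian varieties, and by Alexeev--Engel \cite{AE} for $K3$ surfaces of every degree, using the rational curves in $|L|$. Recently, Birkar \cite{Bir26} has constructed preferred divisors from jets, for varieties that satisfy numerical and genericity conditions. No such construction is known in general. The other possibility is to identify all the limits with each other. This leads to spaces of Baily--Borel type (see \cite{ABB,BL24,BFMT}), whose boundary points retain little of the degenerate variety. Compactifications by polarized varieties alone are known in special cases, such as $K3$ surfaces of degree two (Shah \cite{Shah}) and abelian varieties (Nakamura \cite{Nakamura}). Their existence in general is the ``weak K-moduli'' problem formulated by Odaka (\cite[Conj. 1.8]{Od20}; see \cite[\S4]{Od22} for the version with Artin stacks).

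\smallskip

In this paper we construct such a compactification in all dimensions, and also for pairs. The rule is the following (Def. \ref{defss}). A polarized slc Calabi--Yau variety $(X,L)$ is \emph{semistable} if some member of $|L|$ contains no log canonical center, and if Mumford's inequality for Chow semistability holds for those isotrivial degenerations of $(X,L)$ that are again slc and Calabi--Yau. Our main result (Thm. \ref{mainthm1}) is that, for fixed dimension and volume, \emph{the semistable varieties form an open substack of finite type, which has a projective good moduli space}. Every smooth, or klt, $(X,L)$ with $\sH^0(X,L)\neq0$ is semistable and is identified with no other variety. On any moduli space of finite type, the condition $\sH^0(X,L)\neq 0$ holds once $L$ is replaced by a fixed power. So the theorem applies to all polarized Calabi--Yau manifolds, including hyperk\"ahler manifolds and abelian varieties. It also gives a canonical form of the Kulikov--Persson--Pinkham theorem, with slc fibers, in every dimension: the semistable models of a degeneration are exactly the models of minimal Chow height.

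\smallskip

The idea is to use all the divisors of $|L|$ at once. Sending $D$ to the moduli point of $(X,\epsilon D)$ defines a rational map from $|L|$ to the projective moduli space of marked varieties. The first step is to show that this map is given by a canonical vector valued homogeneous polynomial $\tau$ on $\sH^0(X,L)$, whose degree does not drop when $X$ degenerates. The second step is to apply geometric invariant theory to $\tau$, instead of to the equations of $X$. A semistable limit of equations can have bad singularities. In contrast, we show that every semistable limit of the forms $\tau$ is the form of an slc Calabi--Yau variety.

\smallskip

For $K3$ surfaces of degree $2d$, the result is a compactification that involves no choice at all, and one more for each multiple of the polarization. We prove that their normalizations are semitoroidal (Thm. \ref{mainthm2}). The proof uses the periods of Kulikov surfaces, due to Friedman and Friedman--Scattone \cite{Friedman,FS}, and the characterization of semitoroidal compactifications by Alexeev--Engel.

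\smallskip

The paper is organized as follows. Section \ref{sectpairs} contains the definitions, and section \ref{sectstable} recalls the results on marked pairs on which everything rests. In section \ref{sectlattice} we compare the models of a degeneration and attach a model to every lattice of sections. The comparison is a Calabi--Yau analogue of the theorem of Wang--Xu \cite{WX} that stable limits minimize a height. Valuations of sections along log canonical places are studied, for a different purpose, by Blum--Liu \cite{BL26}. The form $\tau$ is introduced in section \ref{sectform}. The main theorem is proved in section \ref{sectmoduli}, where the link between heights and invariants is the usual one from invariant theory (cf. \cite{Mumford,WX}). Section \ref{sectk3} treats $K3$ surfaces.

\smallskip

Two limitations should be noted. Our stack can have positive dimensional stabilizers along the boundary, so it answers the weak K-moduli problem in its Artin stack form. For an open substack this cannot be avoided (Ex. \ref{excubic}). Also, we do not determine the semifans that occur for $K3$ surfaces, and we do not know when they are fans. The analogous construction for principally polarized abelian varieties gives the second Voronoi fan (Ex. \ref{extheta}), so a combinatorial description would be of real interest.

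%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polarized Calabi--Yau pairs}\label{sectpairs}
We use the terminology of \cite{KM,Kollar} for singularities and for locally stable families.

\begin{convention}
We work over $\bC$. As in \cite{Bir22}, bases of families are reduced, and moduli stacks carry their reduced structure. We fix an integer $n\ge1$ and positive rational numbers $b$ and $v$. Line bundles on moduli stacks are written additively.
\end{convention}

\begin{definition}
A \emph{polarized Calabi--Yau pair} $(X,B,L)$ consists of:
\begin{itemize}
\item[i)] a connected projective slc pair $(X,B)$ of dimension $n$ with $K_X+B\sim_\bQ0$, where $B$ is $b$ times an effective integral divisor (possibly zero);
\item[ii)] a reflexive sheaf $L$ of rank one, invertible in codimension one, such that some reflexive power $L^{[r]}$ is an ample line bundle and $(L^n)=v$.
\end{itemize}
A \emph{family} over $S$ is a projective locally stable morphism $f:(\calX,\calB)\to S$, with $\calB$ equal to $b$ times a relative Mumford divisor, together with a sheaf $\calL$, such that the geometric fibers are as above. All the $\calL^{[k]}$ are required to be flat over $S$ and to commute with base change.
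\end{definition}

These families are parameterized by an algebraic stack $\calC$, locally of finite type. Indeed, the families $(\calX,\calL)$ form an algebraic stack by \cite[\S5]{AH}. Relative Mumford divisors and local stability are representable by \cite[Ch. 4 and 7]{Kollar}. Finally, the condition $K_X+B\equiv0$ is open and closed, and it implies $K_X+B\sim_\bQ0$ by \cite{Gongyo}.

\smallskip

By the Kodaira vanishing theorem for slc pairs \cite[Thm. 1.7]{Fujino}, $\sH^i(X,L^{[k]})=0$ for $i,k>0$. So the sheaves $f_*\calL^{[k]}$, $k>0$, are locally free and commute with base change. We set $\calV=f_*\calL$ and denote its rank by $N$. On any quasi-compact open part of $\calC$ where $N>0$, we have three $\bQ$-line bundles. The Hodge bundle $\lambda$ is defined by $K_{\calX/S}+\calB=f^*\lambda$. The other two are
\begin{equation}
\eta=\frac{\langle\calL,\dots,\calL\rangle}{(n+1)v},\qquad \kappa=\eta-\frac{\det\calV}{N},
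\end{equation}
where $\langle\calL,\dots,\calL\rangle$ is the Deligne pairing of $n+1$ copies of $\calL$; its class is $f_*(\calL^{n+1})$. The scalar automorphisms of $L$ act with weight $1$ on $\eta$, and with weight $0$ on $\lambda$ and $\kappa$. We call $\kappa$ the \emph{Chow bundle}.

\smallskip

The \emph{lc centers} of an slc pair are its irreducible components and the images of the lc centers of its normalization, where the conductor is added to the boundary. Log discrepancies and \emph{lc places} (divisors of log discrepancy $0$) also refer to the normalization.

\begin{definition}
A section $s\in\sH^0(X,L)$ is \emph{admissible} if its zero set, that is, the zero set of the section $s^r$ of the line bundle $L^{[r]}$, contains no lc center of $(X,B)$. Equivalently, $s$ defines a divisor $D$ such that $(X,B+\epsilon D)$ is slc for $0<\epsilon\ll1$. The pair $(X,B,L)$ is \emph{admissible} if it has an admissible section.
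\end{definition}

Admissibility is an open condition in families, by inversion of adjunction. If $(X,B)$ is klt, every nonzero section is admissible.

\smallskip

A \emph{Calabi--Yau test configuration} of $(X,B,L)$ is a $\bC^*$-equivariant family of polarized Calabi--Yau pairs over $\bA^1$, with an identification of the fiber over $1$ with $(X,B,L)$. Gluing it to the constant family over $\bP^1\setminus\{0\}$ gives a family $(\overline{\calX},\overline{\calB},\overline{\calL})$ over $\bP^1$. Its \emph{Chow weight} is
\begin{equation}
\deg_{\bP^1}\kappa=\frac{(\overline{\calL}^{\,n+1})}{(n+1)v}-\frac{\deg f_*\overline{\calL}}{N}.
\end{equation}

\begin{definition}\label{defss}
A polarized Calabi--Yau pair is \emph{semistable} if it is admissible and all its Calabi--Yau test configurations have non-negative Chow weight.
\end{definition}

The inequality is that of Mumford \cite{Mumford}. The differences from Chow semistability are that $L$ need not be very ample, and that only degenerations inside $\calC$ are tested.

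%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Summary of the results of Koll\'ar--Xu and Birkar}\label{sectstable}
Let $\calP$ be the stack of quadruples $(X,B,L,s)$ with $s$ admissible. It is an open substack of the total space of $\calV$. To give $(L,s)$ is the same as to give the divisor $D$ of $s$. This remains true in families, because for a $\bQ$-Cartier relative Mumford divisor $\calD$ on a locally stable family over a reduced base, the sheaves $\calO(k\calD)$ are flat and commute with base change \cite[2.79 and 4.33]{Kollar}. Thus $\calP$ is the stack of stable Calabi--Yau pairs of \cite{KX,Bir22}.

\begin{theorem}[Koll\'ar--Xu, Birkar, Patakfalvi--Xu]\label{thmstable}
The stack $\calP$ is a proper Deligne--Mumford stack of finite type, with a projective coarse moduli space $P$. For every sufficiently large rational number $c$, the $\bQ$-line bundle $\eta+c\lambda$ descends to an ample $\bQ$-line bundle on $P$.
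\end{theorem}

The first assertion combines the existence and uniqueness of limits \cite{KX} with boundedness \cite[Cor. 1.8]{Bir23}; see \cite[Thm. 1.14]{Bir22} and its proof. For the second, take $\epsilon=1/c$ so small that all the pairs $(X,B+\epsilon D)$ are slc. The Deligne pairing of $n+1$ copies of $K_{\calX/S}+\calB+\epsilon\calD=f^*\lambda+\epsilon\calL$ is $(n+1)v\epsilon^{n+1}(\eta+c\lambda)$. By \cite[Thm. 1.2]{PX}, this class is ample on the normal proper base of any family of stable pairs in which each isomorphism class occurs finitely often. One applies this to a finite cover of $\calP$ by a normal scheme.

\smallskip

The admissible pairs form an open substack $\calA\subset\calC$, the image of $\calP$. In particular, $\calA$ is of finite type, and $N$ takes finitely many values on it.

\begin{notation}\label{notq}
Since $N$ is locally constant, we fix its value from now on, and replace $\calA$, $\calP$ and $P$ by the corresponding open and closed parts. We also fix $c$ as in Thm. \ref{thmstable}, and a positive multiple $q$ of $N$ such that
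$$\ell=q(\eta+c\lambda)$$
is a line bundle on $\calA$ whose pull-back to $\calP$ comes from a very ample line bundle on $P$. The space of sections of this very ample bundle is denoted $W$.
\end{notation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The model associated to a lattice of sections}\label{sectlattice}
Let $R=\bC[[t]]$ and $K=\bC((t))$, and let $(X,B,L)$ be a polarized Calabi--Yau pair over $K$. A \emph{model} is a family $(\calX,\calB,\calL)$ over some $R_e=\bC[[t^{1/e}]]$, with an identification of its generic fiber with the base change of $(X,B,L)$. We denote it by $\calX$, and its central fiber by $X_0$. Models, and lattices in $K$-vector spaces, are identified with their base changes. So when finitely many of them are compared, we may assume that all are defined over $R$.

\smallskip

A model determines lattices $\sH^0(\calX,\calL^{[k]})\subset\sH^0(X,L^{[k]})$, and it is recovered from them by taking $\Proj$. The total space is regular at the generic points of $X_0$, and $\calL^{[k]}$ is $S_2$. Hence a section on $X$ lies in the lattice if and only if it is regular at these points. By Thm. \ref{thmstable}, an admissible section $s\in\sH^0(X,L)$ has a \emph{stable limit}: the unique model such that $s\in\sH^0(\calX,\calL)$ and $s|_{X_0}$ is admissible.

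\subsection{Heights of models}
Let $\mu$ be one of our $\bQ$-line bundles, and let $u$ be a nonzero element in the fiber of a multiple $j\mu$ at $(X,B,L)$. Each model $\calX$ gives a lattice in this line, and so an order of vanishing $\ord_\calX(u)$, normalized by $\ord(t)=1$. We define the \emph{height}
$$h_\mu(\calX)=\tfrac1j\ord_\calX(u).$$
The difference between the heights of two models does not depend on $u$. We call $h_\kappa$ the \emph{Chow height}.

\begin{lemma}\label{lemcrepant}
For any two models, $h_\lambda(\calX)=h_\lambda(\calX')$, and every component of $X_0$ is an lc place of $(\calX',\calB'+X_0')$.
\end{lemma}
\begin{proof}
This is standard. For divisible $r$, the log canonical bundles $r(K_\calX+\calB+X_0)$ and $r(K_{\calX'}+\calB'+X_0')$ are trivial. Since $\sH^0(X,\calO_X)=K$, we can choose generators $\Omega$ and $\Omega'$ with $\Omega'=t^{ra}\Omega$, where $a=h_\lambda(\calX)-h_\lambda(\calX')$. A component of $X_0$ has multiplicity one, so its log discrepancy with respect to $(\calX',\calB'+X_0')$ is $a$. This pair is slc, so $a\ge0$. By symmetry, $a=0$.
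\end{proof}

\begin{lemma}\label{lemcompare}
Let $\calX'$ be the stable limit of an admissible section $s$, and let $\calX$ be any model with $s\in\sH^0(\calX,\calL)$. Then
$$\sH^0(\calX',\calL'^{[k]})\subseteq\sH^0(\calX,\calL^{[k]})\ \textrm{ for all } k\ge0,\qquad h_\eta(\calX')\le h_\eta(\calX).$$
The heights are equal only if $\calX=\calX'$.
\end{lemma}
\begin{proof}
Let $\calD'$ be the divisor of $s$ on $\calX'$, and let $\sigma\in\sH^0(\calX',\calL'^{[k]})$. The rational function $\sigma/s^k$ is regular outside $\calD'$. Let $F$ be a component of $X_0$. By Lemma \ref{lemcrepant}, the center of $F$ on $\calX'$ is an lc center of $(\calX',\calB'+X'_0)$. It is not contained in $\calD'$, because $(\calX',\calB'+\epsilon\calD'+X_0')$ is slc. Thus $\ord_F(\sigma/s^k)\ge0$. As $s$ is a regular section of $\calL$, it follows that $\sigma$ is a regular section of $\calL^{[k]}$ along $F$. This proves the inclusion.

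Let $p$ and $p'$ be the projections to $\calX$ and $\calX'$ from the normalized graph of the birational map between them. The identification of the generic fibers gives
$$p^*\calL=p'^*\calL'+E,$$
with $E$ a $\bQ$-Cartier divisor supported on the central fiber. For divisible $k$ the bundle $\calL'^{[k]}$ is globally generated, so the inclusion just proved gives $E\ge0$. By multilinearity of the Deligne pairing,
\begin{equation}
(n+1)v\,\bigl(h_\eta(\calX)-h_\eta(\calX')\bigr)=\sum_{i=0}^n E\cdot(p^*\calL)^i\cdot(p'^*\calL')^{n-i}.
\end{equation}
Each term is non-negative, since $p^*\calL$ and $p'^*\calL'$ are nef on the central fiber. Suppose that the sum is zero. Then $E\cdot(p'^*\calL')^n=0$. As $\calL'$ is ample, $E$ has coefficient zero along every component of $X_0'$. So every section of $\calL^{[k]}$ is regular along these components as a section of $\calL'^{[k]}$. The two models then have the same lattices of sections, and they coincide.
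\end{proof}

\subsection{The stable limit of a general section}
We now show that the stable limit of a general element of a lattice contains the whole lattice.

\begin{proposition}\label{proplattice}
Assume that $(X,B,L)$ is admissible, and let $\Lambda\subset\sH^0(X,L)$ be a lattice. There is a unique model $\calX_\Lambda$ such that
\begin{itemize}
\item[i)] $\Lambda\subseteq\sH^0(\calX_\Lambda,\calL)$;
\item[ii)] some $s\in\Lambda$ restricts to an admissible section on the central fiber.
\end{itemize}
If $\calY$ is any other model satisfying {\rm i)}, then $\sH^0(\calX_\Lambda,\calL)\subseteq\sH^0(\calY,\calL)$ and $h_\eta(\calX_\Lambda)<h_\eta(\calY)$.
\end{proposition}
\begin{proof}
A model satisfying i) and ii) is the stable limit of $s$. So the last assertion follows from Lemma \ref{lemcompare}, and it implies the uniqueness.

For the existence, let $\calX^1$ be the stable limit of some admissible section $s_1$. We may assume that it is defined over $R$. Let $Y$ be a log resolution of the normalization of $(\calX^1,\calB^1+X^1_0)$ on which the fractional ideal $\mathfrak a$ generated by the functions $\gamma/s_1$, $\gamma\in\Lambda$, is invertible. The center on $Y$ of an lc place of $(\calX^1,\calB^1+X^1_0)$ is a stratum of the coefficient one part of the crepant boundary. Let $Z_1,\dots,Z_k$ be those strata that lie in the central fiber. For each $i$, the map $\Lambda/t\Lambda\to\mathfrak a\otimes\bC(Z_i)$ is $\bC$-linear and nonzero. Choose $s\in\Lambda$ whose class lies in none of the kernels. A coset of $t\Lambda$ is Zariski dense in $\sH^0(X,L)$, so we can also take $s$ admissible on $X$. Now $s/s_1$ generates $\mathfrak a$ at the generic point of every $Z_i$, and therefore
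\begin{equation}\label{eqgeneral}
\ord_F(\gamma/s)\ge0\quad\textrm{for all }\gamma\in\Lambda
\end{equation}
and all lc places $F$ of $(\calX^1,\calB^1+X^1_0)$ centered in the central fiber. The inequality \eqref{eqgeneral} persists after a base change to $R_e$. Indeed, the base change map is finite and crepant for these pairs, so an lc place restricts to a multiple of an lc place (cf. \cite[Prop. 5.20]{KM}).

Let $\calX_\Lambda$ be the stable limit of $s$. By Lemma \ref{lemcrepant}, \eqref{eqgeneral} applies to each component $F$ of its central fiber. Since $s$ generates $\calL$ at the generic point of $F$, every $\gamma\in\Lambda$ is regular there. This gives i), and ii) holds by construction.
\end{proof}

\begin{remark}\label{remown}
If a model $\calX$ has admissible central fiber, then $\calX=\calX_\Lambda$ for $\Lambda=\sH^0(\calX,\calL)$, because every section on $X_0$ lifts to $\calX$.
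\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The form associated to a polarized Calabi--Yau pair}\label{sectform}
In this section we encode an admissible pair in a homogeneous polynomial. We then show that, over the semistable polynomials, this encoding is proper and finite-to-one.

\subsection{The construction of the form}
Let $(X,B,L)$ be an admissible pair over $\bC$, and let $\ell_X$ be the fiber of $\ell$ at this point of $\calA$. For an admissible section $s$, we can evaluate the elements of $W$ at the point $(X,B,L,s)$ of $\calP$. As $\ell$ is pulled back from $\calA$, the values lie in the line $\ell_X$, which does not depend on $s$. We obtain a nonzero vector
$$\tau(s)\in W^*\otimes\ell_X.$$
Up to a scalar, it is the moduli point of $(X,B,L,s)$ in the projective embedding of $P$ given by $W$.

\begin{lemma}\label{lemform}
The function $\tau$ extends to a homogeneous polynomial of degree $q$ on $\sH^0(X,L)$, and $\tau(s)\ne0$ if and only if $s$ is admissible. As the pair varies, these polynomials define a nowhere vanishing section of $W^*\otimes\Sym^q(\calV^*)\otimes\ell$ on $\calA$.
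\end{lemma}
\begin{proof}
The function $\tau$ is regular on the dense open set of admissible sections. Multiplication by $a\in\bC^*$ is an isomorphism from $(X,B,L,s)$ to $(X,B,L,as)$, and it acts on $\ell_X$ by $a^q$. So $\tau(as)=a^q\tau(s)$.

Let $s(t)\in\sH^0(X,L)\otimes R$ be an arc that is admissible over $K$. Let $\calX'$ be its stable limit, and let $\calX_\triv$ be the constant model. Since $W$ has no base points on $\calP$, we have $\ord_{\calX'}\tau(s(t))=0$. By Lemmas \ref{lemcrepant} and \ref{lemcompare}, the order of $\tau(s(t))$ in the constant model is
$$h_\ell(\calX_\triv)-h_\ell(\calX')=q\bigl(h_\eta(\calX_\triv)-h_\eta(\calX')\bigr)\ge0.$$
Equality holds exactly when $\calX'=\calX_\triv$, that is, when $s(0)$ is admissible. A rational function on an affine space with no pole along any such arc is a polynomial. This proves the first assertion.

Now take a family in $\calA$ over a reduced scheme $S$ of finite type, with $\calV$ and $\ell$ trivialized, and a point $0\in S$. Choose $s_1,\dots,s_k\in\bC^N$, admissible on the fiber over $0$, such that evaluation at these points is an isomorphism from the space of forms of degree $q$ to $\bC^k$. The $s_i$ stay admissible near $0$, so the $\tau(s_i)$ are regular there. The coefficients of $\tau$ are fixed linear combinations of the $\tau(s_i)$, so they are regular too.
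\end{proof}

\subsection{Framed pairs}
Let $\calZ\to\calA$ be the frame bundle of $\calV$. It parameterizes the admissible pairs together with a basis of $\sH^0(X,L)$, and $\calA=[\calZ/\GL_N]$. An automorphism that fixes a basis fixes an admissible section. So the stabilizers of $\calZ$ are finite by Thm. \ref{thmstable}, and $\calZ$ is a Deligne--Mumford stack of finite type.

Let $\bP$ be the projective space of nonzero $W^*$-valued forms of degree $q$ on $\bC^N$. By Lemma \ref{lemform}, $\tau$ defines a $\GL_N$-equivariant morphism
$$\Phi:\calZ\to\bP,\qquad \Phi^*\calO(1)\cong\ell.$$
Let $\bP^\sst$ be the semistable locus for the action of $\SL_N$, and let $\calZ^\sst=\Phi^{-1}(\bP^\sst)$. If $I$ is an $\SL_N$-invariant homogeneous polynomial of degree $j$ in the coefficients of a form, then
\begin{equation}\label{eqinv}
I(\tau\circ g)=(\det g)^{jq/N}\,I(\tau)\quad\textrm{for } g\in\GL_N.
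\end{equation}
Thus $I(\tau)$ is a section on $\calA$ of
\begin{equation}\label{eqbundle}
j\ell-\tfrac{jq}{N}\det\calV=jq(\kappa+c\lambda).
\end{equation}
The following is the key point of the paper.

\begin{proposition}\label{propfinite}
The morphism $\Phi:\calZ^\sst\to\bP^\sst$ is proper and quasi-finite.
\end{proposition}
\begin{proof}
Everything is of finite type over $\bC$, so the valuative criteria can be checked with $R=\bC[[t]]$. Two $R$-points of $\calZ$ with the same generic point are two models with admissible central fibers and the same lattice $\sH^0(\calX,\calL)$. They coincide by Remark \ref{remown} and Prop. \ref{proplattice}. So $\calZ$ is separated.

Next, consider a $K$-point of $\calZ$ whose image extends to an $R$-point of $\bP^\sst$. Let $\Lambda\subset\sH^0(X,L)$ be the lattice spanned by the given basis. After a base change, the model $\calX_\Lambda$ is defined over $R$. Put
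$$\Lambda'=\sH^0(\calX_\Lambda,\calL)\supseteq\Lambda.$$
We claim that $\Lambda'=\Lambda$. Trivialize $\ell$ on the model $\calX_\Lambda$, and let $\tau'$ be the form written in a basis of $\Lambda'$. Its coefficients lie in $R$, because $\calX_\Lambda$ is an $R$-point of $\calA$. In the given basis of $\Lambda$ the form is $\tau'\circ g$, for a matrix $g$ with entries in $R$. Some element of $\Lambda$ is admissible on the central fiber, so $\tau'\circ g$ is nonzero modulo $t$. Its reduction is therefore the limit point in $\bP$, which is semistable by assumption. So $I(\tau'\circ g)$ is a unit of $R$ for some invariant $I$ of positive degree. Since $I(\tau')$ and $\det g$ lie in $R$, \eqref{eqinv} shows that $\det g$ is a unit. This proves the claim. The given basis is thus a frame for $\calX_\Lambda$, and the $K$-point extends to an $R$-point of $\calZ^\sst$. Hence $\Phi$ is proper over $\bP^\sst$.

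Finally, suppose that a fiber of $\Phi$ over $\bP^\sst$ has positive dimension. As it is proper, it receives a non-constant map from a smooth projective curve $C$. We get a framed family over $C$ whose form is constant up to a scalar. Choose $s\in\bC^N$ at which this form does not vanish. By Lemma \ref{lemform}, $s$ is admissible on every fiber, so it defines a map $C\to\calP$. The composite $C\to P$ is constant, because it is given by $\tau(s)$. After a finite \'etale cover of $C$, the family $(\calX,\calB,\calL,s)$ is then constant. The frame is now a morphism from a projective curve to the affine variety of bases of a fixed vector space, so it is constant as well. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The moduli space of semistable pairs}\label{sectmoduli}
We can now state the main result. For good moduli spaces we refer to Alper \cite{Alper}.

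\begin{theorem}\label{mainthm1}
Fix the dimension $n$, the volume $v$, and the coefficient $b$.
\begin{enumerate}
\item The semistable polarized Calabi--Yau pairs form an open substack $\calM\subset\calC$ of finite type.
\item The stack $\calM$ has a projective good moduli space $M$. For every sufficiently large rational number $c$, the $\bQ$-line bundle $\kappa+c\lambda$ descends to an ample $\bQ$-line bundle on $M$.
\item Every klt pair with $\sH^0(X,L)\ne0$ is semistable. These pairs form the full preimage of an open subset of $M$, which is their coarse moduli space.
\item Every $K$-point of $\calM$ has a model with semistable central fiber. These models are exactly the models of minimal Chow height. The central fiber can be chosen polystable (a closed point of $\calM$), and it is then unique up to isomorphism.
\end{enumerate}
\end{theorem}

We first identify semistability in the sense of Def. \ref{defss} with semistability of the form $\tau$. This shows in particular that the latter does not depend on the choices made in \ref{notq}. The proof of the theorem is completed in \S\ref{sectproof1}. Until then, we call a pair \emph{$\tau$-semistable} if it is a point of the open substack $[\calZ^\sst/\GL_N]$ of $\calA$.

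\subsection{The models of minimal height}
\begin{proposition}\label{propheight}
A $\tau$-semistable pair over $K$ has a model with $\tau$-semistable central fiber. A model has this property if and only if it minimizes $h_\kappa$ among all models.
\end{proposition}
\begin{proof}
Choose a basis of $\sH^0(X,L)$. By semistable reduction in invariant theory \cite[Lemma 5.3]{Mumford}, after a base change and a change of basis, the image point in $\bP^\sst(K)$ extends to $\bP^\sst(R)$. Prop. \ref{propfinite} then gives a model with $\tau$-semistable central fiber.

Let $\calX$ be any such model, and let $I$ be an invariant of degree $j>0$ such that $I(\tau)$ does not vanish at $X_0$. Let $\calY$ be a model with admissible central fiber. By \eqref{eqbundle} and Lemma \ref{lemcrepant},
$$0\le\ord_\calY I(\tau)=\ord_\calY I(\tau)-\ord_\calX I(\tau)=jq\bigl(h_\kappa(\calY)-h_\kappa(\calX)\bigr).$$
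If equality holds, then $I(\tau)$ does not vanish at $Y_0$, and so $Y_0$ is $\tau$-semistable.

If the central fiber of $\calY$ is not admissible, put $\Lambda=\sH^0(\calY,\calL)$. By Prop. \ref{proplattice}, $\sH^0(\calX_\Lambda,\calL)=\Lambda$ and $h_\eta(\calX_\Lambda)<h_\eta(\calY)$. Thus $h_\kappa(\calY)>h_\kappa(\calX_\Lambda)\ge h_\kappa(\calX)$.
\end{proof}

\subsection{The numerical criterion}
\begin{proposition}\label{propcriterion}
A polarized Calabi--Yau pair over $\bC$ is semistable if and only if it is $\tau$-semistable.
\end{proposition}
\begin{proof}
Both conditions include admissibility. A Calabi--Yau test configuration gives a model $\calX$ of the constant pair over $K$, and its Chow weight is $h_\kappa(\calX)-h_\kappa(\calX_\triv)$. If the pair is $\tau$-semistable, this is non-negative by Prop. \ref{propheight}.

Conversely, assume that $\tau$ is unstable. By the Hilbert--Mumford criterion, there is a one-parameter subgroup $\rho$ of $\SL(\sH^0(X,L))$ with $\tau\circ\rho(t)\to0$ as $t\to0$. Consider the lattice
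$$\Lambda=\rho(t)\bigl(\sH^0(X,L)\otimes R\bigr),$$
and let $s\in\Lambda$ be admissible on the central fiber of $\calX_\Lambda$. Then $\tau(s)$ has order zero in the model $\calX_\Lambda$, and positive order in $\calX_\triv$. By Lemma \ref{lemcrepant}, $h_\eta(\calX_\Lambda)<h_\eta(\calX_\triv)$. On the other hand, $\sH^0(\calX_\Lambda,\calL)\supseteq\Lambda$ and $\det\rho=1$, so $h_{\det\calV}(\calX_\Lambda)\ge h_{\det\calV}(\calX_\triv)$. Therefore
\begin{equation}\label{eqnegative}
h_\kappa(\calX_\Lambda)<h_\kappa(\calX_\triv).
\end{equation}

It remains to see that $\calX_\Lambda$ comes from a test configuration. Say it is defined over $\bC[[u]]$, with $u^e=t$. For $a\in\bC^*$, the substitution $u\mapsto au$ preserves $\Lambda\otimes\bC[[u]]$. By the uniqueness in Prop. \ref{proplattice}, it preserves each of the lattices
$$\sH^0(\calX_\Lambda,\calL^{[k]})\subset\sH^0(X,L^{[k]})((u)).$$
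Each lattice is thus spanned by elements of the form $u^i\sigma$, with $\sigma\in\sH^0(X,L^{[k]})$. The $\bC$-span of all such elements, for all $k$, is a bigraded flat $\bC[u]$-algebra, whose base change to $\bC[[u]]$ is the section ring of $\calX_\Lambda$. It is finitely generated by the graded Nakayama lemma, since its quotient by $u$ is the section ring of the central fiber. Its $\Proj$, with the closure of $B\times\bC^*$ as boundary, is an equivariant family over $\bA^1$ that is constant away from $0$ and induces $\calX_\Lambda$ at $0$. So it is a Calabi--Yau test configuration, and its Chow weight is negative by \eqref{eqnegative}.
\end{proof}

\subsection{Proof of Thm. \ref{mainthm1}}\label{sectproof1}
It suffices to treat each of the finitely many values of $N$. By Prop. \ref{propcriterion}, $\calM=[\calZ^\sst/\GL_N]$. This is open in $\calA$, which proves (1).

Let $Z$ be the coarse moduli space of the separated Deligne--Mumford stack $\calZ^\sst$. By Prop. \ref{propfinite}, $Z\to\bP^\sst$ is a finite $\GL_N$-equivariant morphism. The center of $\GL_N$ acts trivially on $\bP$, so the projective variety $Q=\bP^\sst/\!\!/\SL_N$ is a good quotient of $\bP^\sst$ by $\GL_N$. It follows that $Z$ has a good quotient $M$ by $\GL_N$, which is finite over $Q$ and hence projective. In characteristic zero, push-forward along $\calZ^\sst\to Z$ is exact on quasi-coherent sheaves and preserves the structure sheaf. So the composite $\calM\to[Z/\GL_N]\to M$ is a good moduli space. By \eqref{eqbundle}, the natural ample bundle of $Q$ pulls back to a positive multiple of $\kappa+c\lambda$. The number $c$ was arbitrary subject to Thm. \ref{thmstable}, and $\calM$ does not depend on it. This proves (2).

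Let $(X,B)$ be klt with $\sH^0(X,L)\ne0$. Every nonzero section is admissible, so $\tau$ vanishes only at the origin. In any linear coordinates $x_1,\dots,x_N$, each monomial $x_i^q$ then occurs in $\tau$ with a nonzero coefficient. Hence every nontrivial one-parameter subgroup of $\SL_N$ has weights of both signs on $\tau$, and $\tau$ is stable. The orbit of a stable point is a full fiber of $\bP^\sst\to Q$. Its preimage in $Z$ is a finite union of orbits of dimension $N^2-1$. These orbits are closed, so each of them is a full fiber of $Z\to M$. Thus the klt locus, which is open in $\calM$, is the preimage of an open subset of $M$ and maps bijectively onto it. Since good moduli spaces are universal for maps to algebraic spaces, this proves (3).

The first two assertions of (4) are Prop. \ref{propheight}. For any stack with affine diagonal and a proper good moduli space, the limit of a $K$-point can be taken to be a closed point, after a base change \cite[Thm. A.8]{AHLH}. It is then the unique closed point over the limit in $M$. \qed

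\begin{example}\label{extheta}
If $N=1$, every admissible pair is semistable and $M=P$. For principally polarized abelian varieties we recover the compactification by the pairs $(X,\epsilon\Theta)$. Its normalization is the second Voronoi compactification, by Alexeev \cite{Alexeev}.
\end{example}

\begin{example}
Take $n=v=1$ and $b=\frac16$, and consider the pairs with $B\neq 0$. Then $X=\bP^1$, $L=\calO(1)$, and $B=\frac16(p_1+\dots+p_{12})$, where at most $6$ of the points coincide. Every family is a $\bP^1$-bundle, so $\kappa=0$ and all these pairs are semistable. We obtain the GIT quotient for $12$ points in $\bP^1$. This is the Baily--Borel compactification of the ball quotient of Deligne--Mostow \cite{DM} and Thurston \cite{Thurston}.
\end{example}

\begin{example}\label{excubic}
Take $n=1$, $v=3$ and $B=0$, and consider automorphisms modulo the scalars on $L$. No open substack of $\calC$ containing the smooth cubics is a proper Deligne--Mumford stack. Indeed, a general cubic has $18$ automorphisms, and in such a stack they would act faithfully on the limit at $j=\infty$. This limit is a cycle of $k$ rational curves. For $k\ge2$ its polarized automorphism group has positive dimension, and for $k=1$ it has order $6$.
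\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The compactification for $K3$ surfaces}\label{sectk3}
Let $\calF_{2d}=\Gamma\backslash\mathbb{D}$ be the coarse moduli space of $K3$ surfaces with rational double points and a primitive ample line bundle $H$ of degree $2d$. Fix $m\ge1$, and take $n=2$ and $v=2dm^2$. Since $h^0(H^m)=dm^2+2$, Thm. \ref{mainthm1} gives a morphism
$$\calF_{2d}\to M,\qquad (X,H)\mapsto(X,0,H^m).$$
It is injective, because the Picard group of $X$ has no torsion. Let $\Fbar$ be the normalization of the closure of its image. By Zariski's main theorem, $\calF_{2d}$ is an open subset of the projective variety $\Fbar$.

\begin{theorem}\label{mainthm2}
For all $d$ and $m$, $\Fbar$ is a semitoroidal compactification of $\calF_{2d}$, in the sense of Looijenga.
\end{theorem}

By Alexeev--Engel \cite[Thm. 5.14]{AE}, a normal compactification of $\calF_{2d}$ is semitoroidal if and only if it dominates the Baily--Borel compactification and is dominated by a toroidal one. We check both conditions by counting limits. As in \cite{AE} and \cite[\S2]{Od22}, the second is reduced to a statement about the open parts of the boundary divisors.

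\subsection{Kulikov models and their periods}
We use the following known facts; see \cite[\S\S3, 4 and 7]{AE} for a uniform treatment.
\begin{itemize}
\item[a)] Consider a family of smooth $K3$ surfaces over a punctured curve germ, with an effective relatively ample divisor. After a base change, it has a Kulikov model $Y$ on which the divisor extends to a relatively nef divisor $D_Y$ containing no stratum of $Y_0$. The stable limit is the crepant contraction $\Proj\bigoplus_k\sH^0(Y,\calO(kD_Y))$ of $Y$ (see \cite[Thm. 2.11]{Laza16} and \cite[Thm. 3.12]{AET}).
\item[b)] A Kulikov surface $Y_0$ of Type II or III has a \emph{period point}. It is a homomorphism from the lattice of numerically Cartier classes to $\bC^*$ in Type III, and to the Jacobian of the elliptic double curve in Type II. These surfaces form countably many locally trivial deformation classes. In each class, the period point of a marked surface determines it up to finitely many possibilities (see \cite{Friedman,FS} and \cite[\S\S4, 7]{AE}).
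\item[c)] Let $p$ be a point of a toroidal compactification that lies in the open stratum of a boundary divisor. For any arc through $p$, the period point of the central fiber of a Kulikov model is determined by $p$, up to the countably many choices of deformation class and marking (see \cite[Thm. 4.16]{AE}).
\end{itemize}

Here and below, an \emph{arc} is a map from a pointed smooth algebraic curve whose generic point parameterizes a smooth $K3$ surface. Let $\calX$ be a semistable model of the family over an arc. It is the stable limit of an admissible section, which we can take to be algebraic. So a) gives a Kulikov model $Y\to\calX$. By Kawamata--Viehweg vanishing, the formation of $\sH^0(Y,\calO(kD_Y))$ commutes with base change. Thus
\begin{equation}\label{eqring}
\bigoplus_{k\ge0}\sH^0(X_0,L_0^{[k]})=\bigoplus_{k\ge0}\sH^0\bigl(Y_0,\calO(kD_Y)|_{Y_0}\bigr).
\end{equation}

We also use a simple criterion. Let $g$ be a rational map to a projective variety from a normal compactification of $\calF_{2d}$, or of a finite cover of it, and let $p$ be a point. The limits of $g$ along the arcs through $p$ are the points of the fiber over $p$ of the closed graph of $g$. If there are only countably many, this fiber is finite, and $g$ is regular at $p$ by Zariski's main theorem.

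\begin{lemma}\label{lembb}
The identity of $\calF_{2d}$ extends to a morphism from $\Fbar$ to the Baily--Borel compactification.
\end{lemma}
\begin{proof}
Fix $p\in\Fbar$. By Thm. \ref{mainthm1}(4), every arc through $p$ has a model whose central fiber is one and the same polystable surface $X_0$. Let $Y\to\calX$ be a Kulikov model as above. We bound the possible Baily--Borel limits.

In Type I, $Y_0$ is the minimal resolution of $X_0$. The limit is the period of $Y_0$ with one of its countably many quasi-polarizations. In Type III, the limit is one of the finitely many zero-dimensional cusps. In Type II, it is a point over $j(E)$ on one of finitely many modular curves, where $E$ is the double curve of $Y_0$. Some component of $Y_0$ maps birationally onto a component of $X_0$, and it contains a copy of $E$. As $Y\to\calX$ is crepant, $E$ is an lc place of $X_0$. There are only finitely many non-rational lc places, since they all appear on any log resolution of the normalization of $X_0$. So there are countably many limits in all, and the criterion applies.
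\end{proof}

Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index.

\begin{lemma}\label{lemdivisor}
Let $S$ be a smooth projective toroidal compactification of $\Gamma'\backslash\mathbb{D}$, with simple normal crossing boundary. The rational map $g:S\dashrightarrow\Fbar$ is regular at every point $p$ that lies on exactly one boundary divisor.
\end{lemma}
\begin{proof}
For each arc through $p$, take a semistable model $\calX$ and a Kulikov model $Y\to\calX$. By b) and c), there are countably many possibilities for $Y_0$. Each of them has countably many line bundles, since $\sH^1(Y_0,\calO)=0$. By \eqref{eqring}, there are countably many possibilities for $(X_0,L_0)$, and so for the limit in $M$. The map $\Fbar\to M$ is finite, and the criterion applies.
\end{proof}

\subsection{Proof of Thm. \ref{mainthm2}}
By Lemma \ref{lembb}, it remains to find a toroidal compactification that dominates $\Fbar$. Start with any $S$ as in Lemma \ref{lemdivisor}, and let $\mathfrak b$ be the base ideal of $g$ for some projective embedding of $\Fbar$. Its zero set lies in the boundary. The points of the cone complex of $S$ are the valuations $w$ that are monomial in the boundary coordinates. On each of the finitely many cones, $w(\mathfrak b)$ is the minimum of finitely many integral linear functions of $w$. Choose a smooth projective subdivision on whose cones this function is linear, and replace $S$ by the corresponding toroidal compactification. The new base ideal is the pull-back of the old one with its divisorial part removed. So we now have
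\begin{equation}\label{eqmonomial}
w(\mathfrak b)=0\quad\textrm{for every monomial valuation } w.
\end{equation}

We claim that $g$ is then a morphism. Suppose that $\mathfrak b$ vanishes at a point $p$ of an open boundary stratum $O$. Let $S'\to S$ be the blow-up of the closure of $O$, and let $\Delta$ be the divisor lying over this closure. (If $O$ is a divisor, $S'=S$.) Then $S'$ is again a compactification as in Lemma \ref{lemdivisor}. Choose a point $p'$ over $p$ that lies on no boundary divisor other than $\Delta$. The map $g$ is regular at $p'$, so $\mathfrak b\calO_{S'}$ is principal there. It is not the unit ideal, and its zero set lies in the boundary, so it vanishes along $\Delta$. This contradicts \eqref{eqmonomial}, and the claim follows.

Finally, replace the fan of $S$ by the common refinement of its finitely many translates under $\Gamma/\Gamma'$. The resulting compactification has an action of $\Gamma/\Gamma'$ and an invariant morphism to $\Fbar$. Its quotient is a toroidal compactification of $\calF_{2d}$ that dominates $\Fbar$. \qed

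%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
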